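\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-compact ancient flows by powers of Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-compact convex ancient solution to the $\alpha$-Gauss curvature flow is either a static cylinder or a translator. This holds in every dimension and for every power $\alpha>0$, including the range $\alpha\le 1/2$ in which no translator fits in a cylinder of bounded cross-section. We assume nothing about curvature, growth or asymptotic shape, and we allow non-smooth limits of closed flows. Combined with the classification of translating surfaces by Choi, Choi and Kim, the result lists all non-compact ancient flows in $\R^3$ for $0<\alpha<1/4$.
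\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge1$ and $\alpha>0$. Convex hypersurfaces $\Sigma_t=\p\Omega_t\subset\R^{n+1}$ form a smooth complete solution to the $\alpha$-Gauss curvature flow ($\alpha$-GCF) if they are the images of a smooth family of embeddings with
\begin{equation}
\p_tX=-K^\alpha\nu .
\end{equation}
Here $K$ is the Gauss curvature, $\nu$ is the outer unit normal, and the closed convex sets $\Omega_t$ vary continuously in the local Hausdorff sense. The solution is \emph{ancient} if it exists for $-\infty<t<T$.

\bigskip

A closed strictly convex solution shrinks to a point \cite{Tso,Chow85}. Its rescaled limit is a sphere if $\alpha>\frac1{n+2}$ \cite{AGN,BCD}, and an ellipsoid at the affine-critical power $\alpha=\frac1{n+2}$ \cite{And96}. Below this power, generic curves degenerate \cite{And02}, and there are non-spherical shrinkers in all dimensions for small $\alpha$; see \cite{AR} and its references. Blow-up limits at singularities are ancient solutions, and a degenerating flow may have non-compact ones.

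\bigskip

The basic non-compact ancient solutions are the \emph{translators} $\Omega_t=\Omega_0+t\omega$, $\omega\neq0$. If $\omega=\mathbf e_{n+1}$, the height function of a translator solves
\begin{equation}\label{eq:translator}
\det D^2u=(1+|Du|^2)^{\frac{n+2}2-\frac1{2\alpha}} .
\end{equation}
For $\alpha>\frac12$, Urbas \cite{Urbas} showed that translators correspond to bounded convex domains. For $\alpha\le\frac12$ their domains are unbounded. Jian and Wang \cite{JW} constructed infinitely many of them, and proved that the domain is $\R^n$ when $\alpha<\frac1{n+1}$. Choi, Choi and Kim \cite{CCK,CCKex} classified them for $n=2$ and $\alpha<\frac14$.

\bigskip

This paper answers the following question: \emph{is every non-compact convex ancient solution that moves a translator?} The equality case of the Harnack inequality \cite{Chow91,And94} does not decide it, since the speed of an ancient solution need not attain a space-time maximum. For the mean curvature flow the answer is negative, even for eternal solutions \cite{BLT22}.

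For the $\alpha$-GCF, a positive answer is known in three situations. Loftin and Tsui \cite{LT} treated $\alpha=\frac1{n+2}$, using affine invariance. For curves, it is due to Bourni, Langford and Tinaglia \cite{BLT20} when $\alpha=1$, building on Wang \cite{Wang}, and to Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCN} when $\frac12<\alpha<1$. Finally, Choi, Choi and Daskalopoulos \cite{CCD20} treated Gauss curvature flows that lie in a cylinder of bounded cross-section. There is also a related theorem of Guti\'errez and Huang \cite{GH} for $-w_t\det D^2w=1$, in which two-sided bounds for $w_t$ are assumed. To our knowledge, the question has been open for all $\alpha\le\frac12$ other than $\frac1{n+2}$.

\subsection{Main results}

Singularity models need not be smooth, so we work in the following class.

\begin{definition}[Ancient flow]\label{def:ancient}
Closed convex sets $\Omega_t\subset\R^{n+1}$, $-\infty<t<T$, with non-empty interior form an \emph{ancient flow} if there are smooth closed strictly convex solutions $\p\Omega^j_t$, $t\in[t_j,T_j)$, such that $t_j\to-\infty$, $\liminf T_j\ge T$, and $\Omega^j_t\to\Omega_t$ locally in the Hausdorff sense for each $t<T$.
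\end{definition}

This class contains every blow-up limit with non-empty interior of a closed strictly convex solution, however the base points and scales are chosen. It also contains every smooth complete non-compact ancient solution; see Proposition \ref{prop:approx}.

\begin{theorem}[Classification]\label{thm:main}
Let $n\ge1$ and $\alpha>0$. Suppose that $\Omega_t$ is an ancient flow, or a smooth complete ancient solution, and that it is non-compact at some time. Then one of the following holds.
\begin{enumerate}[(a)]
\item $\Omega_t$ contains a line and does not depend on $t$.
\item $\Omega_t$ is a translator. After a rotation and a parabolic rescaling, its velocity is $\mathbf e_{n+1}$, and $w(y)=\sup_{x\in\Omega_t}\la x,(y,-1)\ra$ is an entire Alexandrov solution to
\begin{equation}\label{eq:dual}
\det D^2w=(1+|y|^2)^{\frac1{2\alpha}-\frac{n+2}2}.
\end{equation}
\end{enumerate}
\end{theorem}

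Equation \eqref{eq:dual} is the Legendre dual of \eqref{eq:translator}. Thus any classification of translators is also a classification of non-compact ancient flows. For surfaces we can use the following result.

\begin{theoremA}[Translating surfaces \cite{CCK,CCKex}]
Let $n=2$, $0<\alpha<\frac14$, and $m=\lceil\alpha^{-1/2}\rceil-1$. The set of translators with velocity $\mathbf e_3$ is the disjoint union of a family $\mathcal X^\infty$ homeomorphic to $\R^{2m+1}$ and families $\mathcal X^k$, $3\le k\le m$, homeomorphic to $\R^{2k-1}\times\Sph^1$. All of them are smooth entire graphs. The blow-down is rotationally symmetric on $\mathcal X^\infty$ and $k$-fold symmetric on $\mathcal X^k$.
\end{theoremA}

\begin{corollary}[Ancient surfaces]\label{cor:surfaces}
Let $n=2$ and $0<\alpha<\frac14$. A non-compact ancient flow is either a static cylinder or, after a rotation and a parabolic rescaling, one of the translators in Theorem A.
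\end{corollary}

\begin{corollary}[Ancient curves]\label{cor:curves}
Let $n=1$ and $\alpha>0$. Up to rigid motions and parabolic rescalings, there is at most one non-compact ancient flow that is not static, and it is a translator.
\end{corollary}

\begin{remark}
We do not study compact ancient flows. Closed ancient curves with $\alpha<\frac13$ were classified by Choi and Sun \cite{CS}, so Corollary \ref{cor:curves} completes the list of smooth convex ancient curves in that range. For $\alpha>\frac12$ the right-hand side of \eqref{eq:dual} is integrable. Hence the bounded cylinder assumed in \cite{CCD20} is automatic for non-compact flows that move.
\end{remark}

\subsection{Outline}

Our strategy has a parallel in \cite{CCK}. There, the difference of two translators is shown to be governed at infinity by a Jacobi field, and two solutions are identified by lowering the growth of their difference until only the Jacobi fields of translations remain. We compare a flow with its own time translates. Their infinitesimal difference is the speed, which is a Jacobi field. The spectral decomposition in \cite{CCK} requires a homogeneous blow-down, and we have none, so both halves of the argument need different tools.

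\begin{enumerate}[(1)]
\item The recession cone of $\Omega_t$ does not change, and the support function is asymptotically independent of time near the boundary of the Gauss image (Section \ref{sec:prelim}).
\item At infinity, the speed is no larger than the Jacobi field of a translation along \emph{any} direction of the recession cone. It follows that this cone is a ray, and that the vertical speed lies between two positive constants (Section \ref{sec:growth}).
\item A vertical speed with these bounds is constant (Section \ref{sec:liouville}).
\end{enumerate}

In step (2) the barrier is the variation of the flow under a one-directional stretch. This is a geometric form of the homogeneity estimate of B\'enilan and Crandall \cite{BC}. The stretch has a favourable sign only near the boundary of the Gauss image, and ancientness makes the error elsewhere harmless.

In step (3) we would like to use the Harnack inequality of Caffarelli and Guti\'errez \cite{CG} for the linearized Monge--Amp\`ere operator. However, the right-hand side of \eqref{eq:dual} violates their doubling hypothesis when $\alpha\ge\frac1{n+1}$. We prove a weaker inequality, Lemma \ref{lem:key}, which only uses doubling under dilations about one point and holds for all $\alpha$. It combines their critical density argument with Moser's logarithmic estimate \cite{Moser} and an integration along rays.

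Section \ref{sec:proofs} collects these results. The appendices treat the approximation of smooth complete solutions and the existence of centered sections.

\section{Preliminary and Notation}\label{sec:prelim}

Throughout the paper we set
\[
\delta:=1-(n+2)\alpha,\qquad p:=\delta/\alpha .
\]

\subsection{Support function and Jacobi fields}

The support function of $\Omega_t$ is $h(\xi,t)=\sup_{x\in\Omega_t}\la x,\xi\ra$. It is convex and $1$-homogeneous in $\xi\in\R^{n+1}$. For a smooth closed strictly convex solution, $X=Dh(\nu)$ is the point with normal $\nu\in\Sph^n$, the tensor $r_{kl}=\nabla_k\nabla_lh+hg_{kl}$ is positive definite, and
\begin{equation}\label{eq:flow}
\p_th=-P,\qquad P:=K^\alpha=(\det r)^{-\alpha}.
\end{equation}
The linearization of \eqref{eq:flow} is $\p_t-\cL$, where
\[
\cL\varphi=\alpha P\,r^{kl}(\nabla_k\nabla_l\varphi+\varphi g_{kl})
\]
and $r^{kl}$ is the inverse of $r_{kl}$. We call the elements of its kernel Jacobi fields.

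\begin{lemma}[Variations by affine maps]\label{lem:jacobi}
Let $e,z\in\R^{n+1}$. Along a smooth closed strictly convex solution, $P$ and $\la e,\nu\ra$ are Jacobi fields, and
\begin{align}
(\p_t-\cL)h&=-(1+n\alpha)P,\label{eq:h}\\
(\p_t-\cL)\big(\la X,z\ra\la e,\nu\ra\big)&=-\big(2\alpha\la e,z\ra+\delta\la e,\nu\ra\la z,\nu\ra\big)P.\label{eq:stretch}
\end{align}
\end{lemma}

\begin{proof}
Only \eqref{eq:stretch} is not immediate from \eqref{eq:flow}. If $\det A>0$, the support function $h_A(\xi)=h(A^T\xi)$ of $A\Omega_t$ obeys the classical rule
\[
\det r[h_A](\nu)=(\det A)^2|A^T\nu|^{-(n+2)}\det r[h]\big(A^T\nu/|A^T\nu|\big).
\]
Hence $\p_th_A=-(\det A)^{2\alpha}|A^T\nu|^\delta(\det r[h_A])^{-\alpha}$. Take $Ax=x+s\la x,z\ra e$ and differentiate at $s=0$.
\end{proof}

We also use the Harnack inequality of Chow \cite{Chow91}; see also \cite{And94}. For a smooth closed strictly convex solution starting at time $t_*$, the function $(t-t_*)^{n\alpha/(1+n\alpha)}P(\nu,t)$ is non-decreasing in $t$ for fixed $\nu$. In particular,
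\begin{equation}\label{eq:harnack}
\p_tP\ge-\frac{P}{t-t_*}.
\end{equation}

\subsection{Cylindrical barriers}

In this subsection, $\Omega_t$ is either an ancient flow or a smooth complete solution. In both cases the sets $\Omega_t$ decrease in $t$.

\begin{lemma}[Long cylinders persist]\label{lem:cyl}
Given $\rho,\tau>0$, there is $c=c(n,\alpha,\rho,\tau)$ with the following property. Let $|e|=1$ and $L\ge2c$. If the closed $\rho$-neighbourhood of $z+[0,L]e$ lies in the interior of $\Omega_{t_0}$, then $z+[c,L-c]e\subset\Omega_t$ for all $t\in[t_0,t_0+\tau]$ at which the flow is defined. A closed strictly convex solution satisfying this hypothesis exists beyond the time $t_0+\tau$.
\end{lemma}

\begin{proof}
By passing to the limit, it suffices to consider smooth solutions. Let $t_0=0$ and
\[
W=\{x:\ |x-\la x,e\ra e|^2+\la x,e\ra^4\le1\},
\]
so that $B_1\subset W\subset B_2$. The Gauss curvature of $\p W$ vanishes wherever $\la\nu,e\ra=0$. Thus for each $\e>0$ there is $c_\e$ with $K^\alpha\le\e+c_\e|\la\nu,e\ra|$ on $\p W$. For $0\le t\le\tau$, consider
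\[
W_t=z+\tfrac\rho2\big(1-\tfrac t{2\tau}\big)W+\big[\tfrac{ct}\tau,\,L-\tfrac{ct}\tau\big]e .
\]
Its boundary is $C^2$. It has inward normal velocity at least $\frac\rho{4\tau}+\frac c\tau|\la\nu,e\ra|$, and satisfies $K^\alpha\le(4/\rho)^{n\alpha}(\e+c_\e|\la\nu,e\ra|)$. We choose $\e$ small and then $c$ large, so that the velocity is strictly larger than $K^\alpha$.

At a first contact of $\p W_t$ with $\Sigma_t$ from the inside, $\Sigma_t$ would have curvature no larger and inward velocity no smaller than those of $\p W_t$. This is impossible, so $W_t\subset\Omega_t$. The last claim follows because a closed strictly convex solution exists until it shrinks to a point \cite{Tso,Chow85}.
\end{proof}

\begin{corollary}\label{cor:cone}
The recession cone $\mathcal C=\{e:\Omega_t+e\subset\Omega_t\}$ does not depend on $t$. If it contains a line, then $\Omega_t$ does not depend on $t$.
\end{corollary}

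\begin{proof}
Let $t_0<t$, let $z$ be an interior point of $\Omega_{t_0}$, and let $e$ be a unit vector in the recession cone of $\Omega_{t_0}$. Lemma \ref{lem:cyl} gives $z+[c,\infty)e\subset\Omega_t$, so $e$ belongs to the recession cone of $\Omega_t$. The opposite inclusion follows from $\Omega_t\subset\Omega_{t_0}$. If $-e\in\mathcal C$ as well, we apply the lemma to $z+[-c,c]e$ and obtain $z\in\Omega_t$.
\end{proof}

From now on we assume that \emph{$\mathcal C\ne\{0\}$ and $\mathcal C$ contains no line}. Then
\[
G:=\{\nu\in\Sph^n:\la e,\nu\ra<0\text{ for all }e\in\mathcal C\setminus\{0\}\}
\]
is open and non-empty. The function $h(\cdot,t)$ is finite on $G$, and its values there determine $\Omega_t$. Moreover, if convex sets converge to $\Omega_t$ locally in the Hausdorff sense, then their support functions converge locally uniformly on the open cone over $G$.

We fix $\nu_0\in G$ and define
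\begin{equation}\label{eq:ell}
E:=\{e\in\mathcal C:\la e,\nu_0\ra=-1\},\qquad \ell(\xi):=\min_{e\in E}\la-e,\xi\ra .
\end{equation}
The set $E$ is compact, $|e|\ge1$ on $E$, $\ell(\nu_0)=1$, and $G=\Sph^n\cap\{\ell>0\}$. For $a>0$, the set $G_a:=\Sph^n\cap\{\ell\ge a\}$ is a compact subset of $G$.

\begin{lemma}[Behaviour near $\p G$]\label{lem:boundary}
If $t_0<t_1<T$ and $0\in\operatorname{int}\Omega_{t_1}$, then $h(\nu,t_1)/h(\nu,t_0)\to1$ as $\ell(\nu)\to0$, $\nu\in G$.
\end{lemma}

\begin{proof}
Choose $\rho>0$ with $B_{2\rho}\subset\Omega_{t_0}$, and let $0<\lambda<1$. For $x\in\Omega_{t_0}$ and $e\in E$, the closed $(1-\lambda)\rho$-neighbourhood of $\lambda x+[0,\infty)e$ lies in $\operatorname{int}\Omega_{t_0}$. By Lemma \ref{lem:cyl}, $\lambda x+ce/|e|\in\Omega_t$ for $t\in[t_0,t_1]$, with $c$ independent of $x$ and $e$. Therefore
\begin{equation}\label{eq:boundary}
h(\nu,t)\ge\lambda h(\nu,t_0)-c\,\ell(\nu)\qquad\text{on }G\times[t_0,t_1].
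\end{equation}
The claim follows, because $h(\nu,t_0)\ge2\rho$, $h(\nu,t_1)\le h(\nu,t_0)$, and $\lambda$ is arbitrary.
\end{proof}

\subsection{Speed of an ancient flow}

Let $\Omega_t$ now be an ancient flow. We denote by $h^j,P^j,X^j$ the quantities of $\Omega^j_t$. For $a<b<T$, define the average speed
\[
P_{a,b}(\xi):=\frac{h(\xi,a)-h(\xi,b)}{b-a}\ge0
\]
on the cone over $G$. By \eqref{eq:harnack}, we have $P^j(\nu,t)\le\frac{t'-t_j}{t-t_j}P^j(\nu,t')$ for $t\le t'$. Since $t_j\to-\infty$, it follows that $h$ is concave in $t$. Hence $P_{a,b}$ is non-decreasing in $a$ and in $b$, and $h$ is continuous on $G\times(-\infty,T)$. By monotonicity in $t$, the convergence $h^j\to h$ is locally uniform there.

Integrating the same inequality, we obtain for each fixed $s>0$
\begin{equation}\label{eq:sandwich}
P_{t-s,t}(\nu)-o(1)\le P^j(\nu,t)\le P_{t,t+s}(\nu)+o(1)\qquad\text{as }j\to\infty.
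\end{equation}
Both bounds are locally uniform in $(\nu,t)$, the first for $t<T$ and the second for $t+s<T$. Finally, we define the backward limit speed
\[
P_\infty(\xi):=\lim_{t\to-\infty}\frac{h(\xi,t)}{|t|}=\inf_{a<b<T}P_{a,b}(\xi).
\]
It is a limit of convex functions, so it is convex and continuous on the cone over $G$. By Dini's theorem, $P_{t,t+s}\to P_\infty$ locally uniformly on $G$ as $t\to-\infty$.

\section{Growth of the speed at infinity}\label{sec:growth}

The function $\ell$ in \eqref{eq:ell} is a minimum of Jacobi fields of translations. The main result of this section bounds the speed by $\ell$, with a constant that only sees the time $t=-\infty$.

\begin{theorem}[Speed bound]\label{thm:speed}
Let $\ell_0=\alpha/(\alpha+|\delta|)$. For all $a<b<T$,
\[
P_{a,b}\le\frac{2(1+|\delta|)}\alpha\Big(\max_{G_{\ell_0}}P_\infty\Big)\,\ell\qquad\text{on }G .
\]
\end{theorem}

\begin{proof}
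Fix $s>0$ with $b+s<T$, and place the origin in $\operatorname{int}\Omega_{b+s}$. Let $t_0<b$ and $0<\e<\frac\alpha{2(1+n\alpha)}$.

\medskip

\textit{Step 1: the test function.} For $t\in[t_0,b]$ we have
\[
sP_{t,t+s}\le h(\cdot,t_0)-h(\cdot,b+s),\qquad h(\cdot,t)\ge h(\cdot,b+s).
\]
By Lemma \ref{lem:boundary}, every sufficiently small $\ell_1\in(0,\ell_0)$ therefore satisfies
\begin{equation}\label{eq:lateral}
\tfrac\alpha2(b-t_0)P_{t,t+s}\le\tfrac\e2h(\cdot,t)\qquad\text{on }\Sph^n\cap\{\ell=\ell_1\},\quad t\in[t_0,b].
\end{equation}
Set $\Lambda(t)=\e+\max_{G_{\ell_0}}P_{t,t+s}$. By \eqref{eq:sandwich}, $P^j\le\Lambda$ on $G_{\ell_0}\times[t_0,b]$ for large $j$. Define
\[
\phi(\nu,t)=h^j(\nu_0,t_0)-\la X^j(\nu,t),\nu_0\ra+|\delta|\int_{t_0}^t\Lambda .
\]
Since $X^j(\nu,t)\in\Omega^j_{t_0}$, we have $\phi\ge0$. We claim that, for large $j$,
\begin{equation}\label{eq:Z}
Z:=\tfrac\alpha2(t-t_0)P^j-\phi\,\ell-\e h^j<0\qquad\text{on }G_{\ell_1}\times[t_0,b].
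\end{equation}

\medskip

\textit{Step 2: the maximum principle.} For large $j$, the inequality \eqref{eq:Z} holds at $t=t_0$ because $h^j>0$. It holds on $\{\ell=\ell_1\}$ by \eqref{eq:lateral} and \eqref{eq:sandwich}.

Suppose that $Z$ first vanishes at $(\bar\nu,\bar t)$. Then $\bar t>t_0$ and $\ell(\bar\nu)>\ell_1$. Choose $e\in E$ with $\ell(\bar\nu)=\la-e,\bar\nu\ra$, and let $Z_e$ be the smooth function obtained by replacing $\ell$ with $\la-e,\nu\ra$ in $Z$. Since $\phi\ge0$, we have $Z_e\le Z$, with equality at $(\bar\nu,\bar t)$. Thus $Z_e$ has a first zero maximum there, and
\begin{equation}\label{eq:max}
(\p_t-\cL)Z_e\ge0\qquad\text{at }(\bar\nu,\bar t).
\end{equation}

On the other hand, we apply Lemma \ref{lem:jacobi} with $z=\nu_0$ and use $\la e,\nu_0\ra=-1$. At $(\bar\nu,\bar t)$ this gives
\begin{align*}
(\p_t-\cL)\big(\phi\la-e,\nu\ra\big)&=\big(2\alpha+\delta\ell\la\nu_0,\bar\nu\ra\big)P^j+|\delta|\Lambda\ell\\
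&\ge2\alpha P^j+|\delta|\ell\,(\Lambda-P^j)\ \ge\ \alpha P^j .
\end{align*}
The last inequality holds because $|\delta|\ell\le\alpha$ if $\ell\le\ell_0$, and $P^j\le\Lambda$ otherwise. Since $P^j$ is a Jacobi field, \eqref{eq:h} yields
\[
(\p_t-\cL)Z_e\le\big(\tfrac\alpha2-\alpha+\e(1+n\alpha)\big)P^j<0 .
\]
This contradicts \eqref{eq:max} and proves \eqref{eq:Z}.

\medskip

\textit{Step 3: passing to the infinite past.} Fix $\nu\in G$, and take $\ell_1<\ell(\nu)$. The convex functions $h^j(\cdot,b)$ converge near $\nu$, so $R:=\limsup_j|X^j(\nu,b)|$ is finite. It does not depend on $t_0$ or $\e$. We evaluate \eqref{eq:Z} at $(\nu,b)$, let $j\to\infty$ using \eqref{eq:sandwich}, and then let $\e\to0$. The result is
\[
\tfrac\alpha2(b-t_0)P_{a,b}(\nu)\le\Big(R+h(\nu_0,t_0)+|\delta|\int_{t_0}^b\max_{G_{\ell_0}}P_{t,t+s}\,dt\Big)\ell(\nu).
\]
We divide by $b-t_0$ and let $t_0\to-\infty$. The bracket divided by $b-t_0$ converges to $P_\infty(\nu_0)+|\delta|\max_{G_{\ell_0}}P_\infty$. Since $\nu_0\in G_{\ell_0}$, the theorem follows.
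\end{proof}

\begin{corollary}\label{cor:ray}
The cone $\mathcal C$ is a ray. If we rotate it to $[0,\infty)\mathbf e_{n+1}$, then there are constants $0<v_0\le M<\infty$ such that
\[
P_\infty(y,-1)=v_0,\qquad v_0\le P_{a,b}(y,-1)\le M
\]
for all $y\in\R^n$ and $a<b<T$.
\end{corollary}

\begin{proof}
We first show that $P_\infty\not\equiv0$. Otherwise $P_{a,b}\equiv0$ by Theorem \ref{thm:speed}. Fix a time and a closed geodesic ball $U\subset G$. By \eqref{eq:sandwich}, $P^j\to0$ uniformly on $U$, so $\int_U\det r[h^j]\to\infty$. This integral is the area of $X^j(U)$, a piece of a convex hypersurface contained in a fixed ball. This is a contradiction.

Suppose that $\mathcal C$ contains linearly independent vectors $e_1,e_2$. Choose $\xi$ with $\la\xi,e_1\ra>0>\la\xi,e_2\ra$. For each $\nu\in G$, the line $\nu+\R\xi$ meets the convex cone $\{\ell>0\}$ in a bounded interval. On this interval $P_\infty$ is convex and $0\le P_\infty\le C\ell$, so $P_\infty$ tends to zero at both ends. Hence $P_\infty(\nu)=0$ for all $\nu\in G$, a contradiction.

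Thus $\mathcal C$ is a ray, and $\ell(y,-1)$ is constant. Theorem \ref{thm:speed} gives the upper bound $M$. The function $P_\infty(y,-1)$ is convex and bounded on $\R^n$, so it is a constant, which is positive by the first paragraph.
\end{proof}

\section{Liouville theorem for the speed}\label{sec:liouville}

We use the coordinates of Corollary \ref{cor:ray}, and write
\[
w(y,t)=h((y,-1),t),\qquad V_{a,b}(y)=P_{a,b}(y,-1),\qquad f(y)=(1+|y|^2)^{p/2}.
\]
We define $w^j$ in the same way, and set $V^j=-\p_tw^j$. Then \eqref{eq:flow} and \eqref{eq:harnack} become
\begin{equation}\label{eq:chart}
\det D^2w^j=f\,(V^j)^{-1/\alpha},\qquad
\p_tV^j=\alpha V^j(w^j)^{kl}V^j_{kl}\ge-\frac{V^j}{t-t_j},
\end{equation}
where $(w^j)^{kl}$ is the inverse of $D^2w^j$. We take $M$ to be the supremum of $V_{a,b}(y)$ over all $y$ and all $a<b<T$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:Vbounds}
v_0-o(1)\le V^j\le M+o(1)\qquad\text{locally uniformly on }\R^n\times(-\infty,T).
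\end{equation}

\begin{theorem}[Constant speed]\label{thm:liouville}
We have $M=v_0$.
\end{theorem}

The key lemma says that a positive supersolution which is small somewhere deep inside a balanced section is also small near its center.

\begin{lemma}[Propagation of smallness to the center]\label{lem:key}
Let $v\in C^\infty(\R^n)$ satisfy $D^2v>0$ and $v(0)=-H<0$. Suppose that $S=\{v<0\}$ is bounded, that $-S\subset2nS$, and that
\[
\kappa_1f\le\det D^2v\le\kappa_2f\quad\text{in }S
\]
for some $\kappa_1,\kappa_2>0$. If $Q\in C^\infty(\overline S)$ is positive and $v^{kl}Q_{kl}\le0$ in $S$, then for every $\eta\in(0,1)$
\[
\inf_{\eta S}Q\le C_\eta\min_{\{v\le-H/2\}}Q ,
\]
where $C_\eta$ depends only on $\eta$, $n$, $p$ and $\kappa_2/\kappa_1$.
\end{lemma}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Fix $\eta\in(0,1)$ and $\e\in(0,M)$. After a time shift, we may assume that $T>0$ and that $V_{a,0}(y_0)>M-\e$ for some $y_0\in\R^n$ and $a<0$. Define
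\[
Q^j:=M+\e-V^j .
\]
By \eqref{eq:sandwich} and \eqref{eq:Vbounds}, on any given compact set and for large $j$,
\begin{equation}\label{eq:Q}
Q^j>0,\qquad \tfrac12v_0\le V^j\le2M,\qquad Q^j(y_0,0)\le3\e .
\end{equation}

\medskip

\textit{Step 1: a large section in the far past.} For $\tau>0$ let $H=16(1+n\alpha)M\tau$. By Lemma \ref{lem:centered}, there is an affine function $l$ such that $v:=w(\cdot,-\tau)-l$ satisfies $v(0)=-H$, and $S:=\{v<0\}$ is bounded with $-S\subset nS$.

We claim that $S$ contains any given ball $B_R$ when $\tau$ is large. If $y\in\p S$ and $|y|\le R$, then $-ny\notin S$, so
\[
H\le\tfrac n{n+1}v(y)+\tfrac1{n+1}v(-ny)-v(0).
\]
The right-hand side does not change when we add an affine function to $v$. Since $0\le w(\cdot,-\tau)-w(\cdot,0)\le M\tau$, it is at most $M\tau+C$, where $C$ is independent of $\tau$. This is impossible for large $\tau$.

We fix $\tau$ so large that $y_0\in\frac14S$. Then $v(y_0)<-\frac34H$ by convexity. Let $v^j=w^j(\cdot,-\tau)-l^j$, where $l^j-l$ is the constant for which $v^j(0)=-H$, and let $S^j=\{v^j<0\}$. Then $v^j\to v$ locally uniformly and $S^j\to S$. For large $j$ we have
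\[
-S^j\subset2nS^j,\qquad v^j(y_0)\le-\tfrac34H,\qquad v^j\ge-(2n+1)H .
\]
The last bound follows from the first by convexity, applied to $y$, $0$ and $-y/(2n)$.

\medskip

\textit{Step 2: a point of almost maximal speed at time $-\tau$.} On $\{v^j\le-H/2\}\times[-\tau,0]$, consider
\[
\Psi(y,t)=l^j(y)-w^j(y,t)-\tfrac H2-2(1+n\alpha)M(t+\tau).
\]
By \eqref{eq:Q},
\[
\big(\p_t-\alpha V^j(w^j)^{kl}\p_{kl}\big)\Psi=(1+n\alpha)(V^j-2M)\le0 ,
\]
whereas this operator annihilates $Q^j$ by \eqref{eq:chart}. Moreover, $\Psi\le0$ on the lateral boundary, $\Psi\le(2n+1)H$ at $t=-\tau$, and
\[
\Psi(y_0,0)\ge\tfrac34H-\tfrac12H-\tfrac18H=\tfrac18H .
\]
Let $q_*$ be the minimum of $Q^j(\cdot,-\tau)$ on $\{v^j\le-H/2\}$. The maximum principle gives $Q^j\ge\frac{q_*\Psi}{(2n+1)H}$. Evaluating at $(y_0,0)$, we obtain
\begin{equation}\label{eq:qstar}
q_*\le24(2n+1)\e .
\end{equation}

\medskip

\textit{Step 3: moving this point to the center.} By \eqref{eq:chart}, the function
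\[
Q:=Q^j(\cdot,-\tau)-\frac{v^j}{n\alpha(-\tau-t_j)}
\]
satisfies $(v^j)^{kl}Q_{kl}\le0$. Also $Q^j(\cdot,-\tau)\le Q\le Q^j(\cdot,-\tau)+o(1)$ on $\overline{S^j}$. By \eqref{eq:chart} and \eqref{eq:Q}, Lemma \ref{lem:key} applies with $\kappa_2/\kappa_1=(4M/v_0)^{1/\alpha}$. Together with \eqref{eq:qstar}, it provides points $y^j\in\eta S^j$ with
\[
V^j(y^j,-\tau)\ge M-C_\eta'\e ,
\]
where $C'_\eta$ is independent of $\e$, $\tau$ and $j$. Let $y_1\in\eta\overline S$ be a limit point of $y^j$. The upper bound in \eqref{eq:sandwich}, with $s=\tau$, gives
\begin{equation}\label{eq:y1}
V_{-\tau,0}(y_1)\ge M-C'_\eta\e .
\end{equation}

\medskip

\textit{Step 4: conclusion.} The function $\hat v:=w(\cdot,0)-l=v-\tau V_{-\tau,0}$ is convex, $\hat v\le0$ on $\overline S$, and $\hat v(0)\ge-2H$. Both $y_1/\eta$ and $-y_1/(n\eta)$ belong to $\overline S$. By convexity,
\[
v(y_1)-v(0)\le\eta H,\qquad \hat v(y_1)-\hat v(0)\ge n\eta\,\hat v(0)\ge-2n\eta H .
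\]
Subtracting these and using \eqref{eq:y1}, we find
\[
V_{-\tau,0}(0)\ge M-C'_\eta\e-16(2n+1)(1+n\alpha)M\eta .
\]
The left-hand side converges to $v_0$ as $\tau\to\infty$. We then let $\e\to0$, and finally $\eta\to0$, to conclude that $v_0\ge M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Write $d\mu=\det D^2v\,dy$ and $|\nabla\varphi|^2=v^{kl}\varphi_k\varphi_l$. The constant $C$ depends only on $n$, $p$ and $\kappa_2/\kappa_1$. We will use that $f$ is radial and satisfies
\begin{equation}\label{eq:f}
s^{|p|}f(y)\le f(sy)\le s^{-|p|}f(y)\quad(0<s\le1),\qquad |y\cdot Df|\le|p|f .
\end{equation}

\medskip

\textit{Step 1: geometry of the section.} Since $-S\subset2nS$, John's lemma gives an ellipsoid $\mathcal E$ centered at $0$ with $\mathcal E\subset S\subset C\mathcal E$. By convexity, $v\ge-(2n+1)H$. If $y\in(1-\theta)S$ and $\xi\in S$, then $y+\theta\xi$ and $y-\frac\theta{2n}\xi$ lie in $S$. Hence
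\begin{equation}\label{eq:grad}
|Dv(y)\cdot\xi|\le CH/\theta .
\end{equation}
In particular $Dv(\frac12S)\subset CH\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid. By \eqref{eq:f},
\begin{equation}\label{eq:mass}
\mu(S)\le C\mu(\tfrac12S)=C\,|Dv(\tfrac12S)|\le CH^n/|S| .
\end{equation}
The product $|S|\mu(S)$ is invariant under linear changes of variables. In coordinates where $\mathcal E$ is the unit ball, Alexandrov's maximum principle \cite{Fig} gives
\[
|v(y)|^n\le C\operatorname{dist}(y,\p S)\,|S|\,\mu(S)\le CH^n\operatorname{dist}(y,\p S).
\]
Therefore the convex set $S':=\{v\le-H/4\}$ lies in $(1-\frac1C)S$, and \eqref{eq:grad} yields
\begin{equation}\label{eq:radial}
|y\cdot Dv(y)|+|y\cdot Dv(0)|\le CH\qquad\text{on }S' .
\end{equation}

\medskip

\textit{Step 2: $Q$ is small on a set of definite measure.} Let $y_*$ minimize $Q$ on $\{v\le-H/2\}$, and put
\[
m=Q(y_*),\qquad F=v+\tfrac H4+\tfrac H{8m}Q .
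\]
Then $F>0$ on $\p S'$ and $F(y_*)\le-H/8$. For a small constant $c=c(n)$, every $\xi\in cH\mathcal E^\circ$ satisfies $|\xi\cdot(y-y_*)|<H/8$ on $S$. So $F(y)-\xi\cdot y$ attains its minimum over $S'$ at an interior point. At that point $DF=\xi$, $D^2F\ge0$ and $F<0$. In particular, the point lies in
\[
A:=\{y\in S':Q(y)\le8(2n+1)m\}.
\]
Wherever $D^2F\ge0$, the arithmetic--geometric mean inequality gives
\[
\det D^2F\le\big(\tfrac1nv^{kl}F_{kl}\big)^n\det D^2v\le\det D^2v .
\]
By the area formula and \eqref{eq:mass},
\begin{equation}\label{eq:A}
\mu(A)\ge|cH\mathcal E^\circ|\ge\mu(S)/C .
\end{equation}

\medskip

\textit{Step 3: the radial derivative of $q:=\log Q$.} We have $|\nabla q|^2\le-v^{kl}q_{kl}$. The cofactor matrix $v^{kl}\det D^2v$ is divergence free. Multiplying by $v^2$, integrating by parts, and using the Cauchy--Schwarz inequality, we obtain
\[
\int_Sv^2|\nabla q|^2d\mu\le4\int_S|\nabla v|^2d\mu=4n\int_S|v|\,d\mu\le CH\mu(S).
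\]
Hence
\begin{equation}\label{eq:energy}
\int_{S'}|\nabla q|^2d\mu\le C\mu(S)/H .
\end{equation}

Next, consider a ray from the origin that meets $S'$ in $\{0\le r\le R\}$. Along it set $\gamma(r)=v_r(r)-v_r(0)$, so that $0\le r\gamma\le CH$ by \eqref{eq:radial}. By \eqref{eq:f},
\begin{align*}
\int_0^Rv_{rr}\,r^{n+1}f\,dr&=\gamma(R)R^{n+1}f(R)-\int_0^R\gamma\,(r^{n+1}f)'\,dr\\
&\le CH\Big(R^nf(R)+\int_0^Rr^{n-1}f\,dr\Big)\le CH\int_0^Rr^{n-1}f\,dr .
\end{align*}
Integrating over all rays gives $\int_{S'}v_{kl}y^ky^l\,d\mu\le CH\mu(S)$. Since $|y\cdot Dq|^2\le(v_{kl}y^ky^l)|\nabla q|^2$, this and \eqref{eq:energy} imply
\begin{equation}\label{eq:Dq}
\int_{S'}|y\cdot Dq|\,d\mu\le C\mu(S).
\end{equation}

\medskip

\textit{Step 4: integration along rays.} We have $sS'\subset S'$ for $0<s\le1$. By \eqref{eq:f} and \eqref{eq:Dq},
\[
\int_{S'}|q(y)-q(\eta y)|\,d\mu(y)\le\int_\eta^1\int_{S'}|sy\cdot Dq(sy)|\,d\mu(y)\,\frac{ds}s\le C\eta^{-n-|p|}\mu(S).
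\]
By \eqref{eq:A}, some $y\in A$ satisfies $|q(y)-q(\eta y)|\le C\eta^{-n-|p|}$. Then $\eta y\in\eta S$ and $Q(\eta y)\le C_\eta m$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and its corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:cone}, $\Omega_t$ is non-compact at all times, and (a) holds if it contains a line. Assume that it does not. By Proposition \ref{prop:approx}, we may assume that $\Omega_t$ is an ancient flow.

After a rotation, Corollary \ref{cor:ray} and Theorem \ref{thm:liouville} give $w(y,b)=w(y,a)-v_0(b-a)$ for all $y\in\R^n$ and $a<b<T$. Since $w$ determines $\Omega_t$, we conclude that
\[
\Omega_b=\Omega_a+(b-a)v_0\,\mathbf e_{n+1}.
\]
By \eqref{eq:Vbounds}, $V^j\to v_0$ locally uniformly. Hence \eqref{eq:chart} and the weak continuity of the Monge--Amp\`ere measure give $\det D^2w=v_0^{-1/\alpha}f$ in the Alexandrov sense. The rescaling $\lambda\Omega_{t/\lambda^{1+n\alpha}}$ multiplies the velocity by $\lambda^{-n\alpha}$, so we may arrange that $v_0=1$.
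\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Consider case (b) of Theorem \ref{thm:main}. In two dimensions, an Alexandrov solution with smooth positive right-hand side is strictly convex and smooth; see \cite{Fig}. The Legendre transform $u$ of $w$ therefore solves \eqref{eq:translator} on $Dw(\R^2)$, and $|Du|\to\infty$ at the boundary of this domain. Since $\alpha<\frac13$, the domain is $\R^2$ by \cite{JW}. Thus $\p\Omega_t$ is a smooth entire translator, and Theorem A applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
When $n=1$, equation \eqref{eq:dual} determines $w$ up to an affine function. Hence it determines $\Omega_t$ up to a translation.
\end{proof}

\appendix

\section{Approximation of smooth complete solutions}

Approximation from inside by closed solutions is also used in \cite{CCD22}. We give a proof that requires no curvature bound.

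\begin{proposition}\label{prop:approx}
A smooth complete non-compact solution on $(-\infty,T)$ is an ancient flow in the sense of Definition \ref{def:ancient}.
\end{proposition}

\begin{proof}
Fix $t_0<T$. Choose an increasing sequence of smooth strictly convex bodies $D^j\subset\operatorname{int}\Omega_{t_0}$ whose interiors exhaust $\operatorname{int}\Omega_{t_0}$. Let $D^j_t$ be their flows starting at time $t_0$, with support functions $h^j$. By the avoidance principle, $D^j_t\subset D^{j+1}_t\subset\Omega_t$. By Lemma \ref{lem:cyl}, their lifespans tend to infinity, and $\Omega'_t:=\overline{\bigcup_jD^j_t}$ has recession cone $\mathcal C$.

We claim that $\Omega_t'=\Omega_t$. If $\mathcal C$ contains a line, this follows as in Corollary \ref{cor:cone}. Otherwise, it suffices to show that $h^j\to h$ on $G$.

Assume that $B_{2\rho}\subset\Omega_{t_0}$, and fix $t_1\in(t_0,T)$. For $\lambda<1$ close to $1$ and $t\in[t_0,t_1]$, the sets
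\[
\widetilde\Omega_t=\lambda^2\,\Omega_{t_0+\lambda^{-1-2(1+n\alpha)}(t-t_0)}
\]
are defined and move with speed $\lambda^{-1}K^\alpha$. Their support function satisfies $\tilde h\le\lambda^2h(\cdot,t_0)$. Let $c$ be the constant in \eqref{eq:boundary}, and let $0<\ell_1<2\rho(\lambda-\lambda^2)/c$.

The points of $\Sigma_{t_0}$ with normal in $G_{\ell_1}$ form a compact set. Hence, for large $j$, the proof of \eqref{eq:boundary} applies to $D^j_t$ and gives
\[
h^j(\nu,t)\ge\lambda h(\nu,t_0)-c\,\ell(\nu),\qquad h^j(\nu,t_0)\ge\lambda h(\nu,t_0)
\]
on $G_{\ell_1}\times[t_0,t_1]$. So $h^j>\tilde h$ at $t=t_0$ and on $\{\ell=\ell_1\}$.

Suppose that $h^j=\tilde h$ for a first time at some $\nu$ with $\ell(\nu)>\ell_1$. Since $\tilde h\le h^j$ near $\nu$, the hypersurface $\p\widetilde\Omega_t$ touches $\p D^j_t$ from the inside at $Dh^j(\nu)$. Its Gauss curvature there is at least that of $\p D^j_t$, which is positive. So it moves inward strictly faster than $\p D^j_t$, which is impossible at a first contact.

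Thus $\tilde h<h^j\le h$ on $G_{\ell_1}\times[t_0,t_1]$. Letting $j\to\infty$, $\ell_1\to0$ and $\lambda\to1$ proves the claim.

By Dini's theorem, $\operatorname{dist}(x,D^j_t)\to\operatorname{dist}(x,\Omega_t)$ locally uniformly on $\R^{n+1}\times[t_0,T)$. A diagonal sequence with $t_0\to-\infty$ completes the proof.
\end{proof}

\section{Centered sections}

The following lemma is due to Caffarelli \cite{Caf}. It applies to $w(\cdot,t)$ in Section \ref{sec:liouville}: if $(x',x_{n+1})\in\operatorname{int}\Omega_t$, then $w(y,t)-x'\cdot y\to\infty$ as $|y|\to\infty$.

\begin{lemma}\label{lem:centered}
Let $w:\R^n\to\R$ be convex, and suppose that $w(y)-x'\cdot y\to\infty$ as $|y|\to\infty$ for some $x'\in\R^n$. For every $H>0$ there is $\xi\in\R^n$ such that
\[
S=\{y:\ w(y)<w(0)+H+\xi\cdot y\}
\]
is bounded and has its centroid at $0$. In particular, $-S\subset nS$.
\end{lemma}

\begin{proof}
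The function $I(\xi)=\int_{\R^n}(w(0)+H+\xi\cdot y-w(y))_+\,dy$ is lower semicontinuous, tends to infinity as $|\xi|\to\infty$, and is finite at $x'$. So it has a minimizer $\xi$.

The corresponding set $S$ is bounded. Otherwise the concave integrand would stay above $H/2$ on a half-infinite cylinder, and $I(\xi)$ would be infinite. The sets for nearby slopes are then uniformly bounded, so $0=DI(\xi)=\int_Sy\,dy$. The inclusion $-S\subset nS$ is the classical property of the centroid of a convex body.
\end{proof}

\end{document}
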